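\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Opt}{\operatorname{Opt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Brunn-Minkowski theory for the transfinite diameter: sums, discs, and ellipses}
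\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the transfinite diameter satisfies $\delta(K+L)\geq\delta(K)+\delta(L)$ for arbitrary compact sets in $\CC^d$, and that for non-pluripolar convex sets equality holds only for homothetic pairs. We then use extremal ellipses to compute the first variation of $\delta$ at any convex body in $\RR^d$, and solve the associated Minkowski problem.
\end{abstract}

\section{Introduction}

Let $K\subset\CC^d$ be compact and nonempty. List the monomials of degree at most $n$ as $e_1,\ldots,e_N$, and let $l_n$ be the sum of their degrees. The \emph{(Fekete-Leja) transfinite diameter} of $K$ is
$$
\delta(K):=\lim_{n\to\infty}\ \max_{z_1,\ldots,z_N\in K}\bigl|\det[e_i(z_j)]\bigr|^{1/l_n}.
$$
The limit exists by a theorem of Zaharjuta \cite{Za}, and for $d=1$ it is the logarithmic capacity. In general it is determined by the behaviour at infinity of the extremal function
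$$
V_K(z):=\sup\Bigl\{\frac{1}{\deg p}\log^+|p(z)|\colon \deg p\geq1,\ \|p\|_K\leq1\Bigr\},
$$
through a formula of Rumely \cite{Ru}.

The extremal function of a single convex set is well understood. Lempert \cite{Le} described it by analytic discs (see also \cite{Mo}). For a convex body in $\RR^d$, Burns, Levenberg and Ma`u \cite{BLM,BLM2} showed that the discs are complexifications of inscribed ellipses. Ma`u \cite{Ma} reduced the case of a polytope to its supporting simplices and strips. Our subject is the way in which the resulting capacity $\delta(K)$ depends on $K$.

For the classical capacities this question is answered by a Brunn-Minkowski theory. Pommerenke \cite{Po} proved that logarithmic capacity is superadditive under sums of planar continua. Borell \cite{Bo} proved the Brunn-Minkowski inequality for the Newtonian capacity of convex bodies. Caffarelli, Jerison and Lieb \cite{CJL} found its equality cases, and Jerison \cite{Je,Je2} solved the corresponding Minkowski problem. Colesanti and Cuoghi \cite{CC} treated the logarithmic capacity of convex bodies in $\RR^n$, which is associated with the $n$-Laplacian. These results concern elliptic equations whose solutions are smooth off the body. The function $V_K$ solves a degenerate Monge-Amp\`ere equation, and is not differentiable off $K$ even when $K$ is a square.

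In this paper we develop the corresponding theory for $\delta$. To our knowledge the following two theorems are new for every $d\geq2$.

\begin{theorem*}[Theorems \ref{thm:bm} and \ref{thm:equality}]
For all nonempty compact sets $K,L\subset\CC^d$,
$$
\delta(K+L)\geq\delta(K)+\delta(L).
$$
If $K$ and $L$ are convex and non-pluripolar, then equality holds if and only if $L=\lambda K+v$ for some $\lambda>0$ and $v\in\CC^d$.
\end{theorem*}

The inequality needs no convexity, connectedness or regularity. The equality statement covers convex bodies in both $\CC^d$ and $\RR^d$, with no smoothness assumption.

Let $\Sph$ be the unit sphere of $\RR^d$ and $h_K$ the support function of $K$. For $h\in C(\Sph)$ put
$$
W(h):=\{x\in\RR^d\colon u\cdot x\leq h(u)\hbox{ for all }u\in\Sph\}.
$$

\begin{theorem*}[Theorems \ref{thm:variation} and \ref{thm:minkowski}]
Let $d\geq2$. For each convex body $K\subset\RR^d$ there is a finite positive measure $\sigma_K$ on $\Sph$ such that
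$$
\frac{d}{d\eps}\Big|_{\eps=0}\log\delta\bigl(W(h_K+\eps\psi)\bigr)=\int\psi\,d\sigma_K\quad\hbox{for all }\psi\in C(\Sph).
$$
The map $K\mapsto\sigma_K$ is a bijection from convex bodies modulo translation onto the finite positive measures $\nu$ on $\Sph$ that satisfy $\int u\,d\nu=0$ and are not concentrated on a great subsphere.
\end{theorem*}

These conditions on $\nu$ are the ones in Minkowski's theorem for volume. We do not settle the equality cases for non-convex sets, or the Minkowski problem for convex bodies in $\CC^d$.

In Section \ref{sec:pluri} we state the known results that will be used.

In Section \ref{sec:sums} we prove the inequality. It follows from a stronger one for Chebyshev constants, which is obtained by testing $p(z+w)$ against a product of two measures.

In Section \ref{sec:discs} we describe convex sets by analytic discs. In Section \ref{sec:equality} we find the equality cases by moving the poles of two such discs in opposite directions.

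In Section \ref{sec:polar} we express $\log\delta(K)$ as an energy of the support function of the Robin indicatrix. In Section \ref{sec:boundary} we bound the equilibrium measure of a real convex body near its boundary. These two ingredients are combined in Section \ref{sec:contact}, where $\sigma_K$ is constructed from the contacts between $\partial K$ and the inscribed ellipses. The Minkowski problem is solved in Section \ref{sec:minkowski}.

\section{Pluripotential theory}\label{sec:pluri}

We write $z\cdot w=\sum z_jw_j$ and $h_K(\xi)=\max_{z\in K}\re(\xi\cdot z)$. The unit circle is $\TT$, and `psh' means plurisubharmonic. We normalize $dd^c$ so that the equilibrium measure $\mu_K=(dd^cV_K^*)^d$ of a non-pluripolar compact set has mass $1$. General references are \cite{Kl} for pluripotential theory and \cite{Sc} for convexity.

Order the multi-indices by degree and then lexicographically, so that $z_1^n$ is the last monomial of degree $n$. This order $\prec$ is compatible with addition. The Chebyshev constants of $K$ are
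$$
T_\alpha(K):=\inf\Bigl\{\|p\|_K\colon p=z^\alpha+\sum_{\beta\prec\alpha}c_\beta z^\beta\Bigr\}.
$$
Let $\Sigma=\{\theta\in\RR^d\colon\theta_j>0,\ \sum\theta_j=1\}$, and let $d\theta$ be normalized Lebesgue measure on $\Sigma$.

\begin{proposition}[\cite{Za,LT,BC}]\label{prop:za}
\begin{enumerate}
\item $\delta$ is monotone, and continuous along decreasing sequences of compact sets. It vanishes exactly on the pluripolar compact sets. For an invertible complex matrix $A$ we have $\delta(AK+v)=|\det A|^{1/d}\delta(K)$.
\item If $K$ is non-pluripolar and $\theta\in\Sigma$, then $T_\alpha(K)^{1/|\alpha|}$ has a positive limit $\tau(K,\theta)$ as $|\alpha|\to\infty$ and $\alpha/|\alpha|\to\theta$. The function $\log\tau(K,\cdot)$ is convex, and
$$
\log\delta(K)=\int_\Sigma\log\tau(K,\theta)\,d\theta.\eqno\qed
$$
\end{enumerate}
\end{proposition}

For $d\geq2$, let $\calH$ be the class of continuous psh functions $\varphi$ on $\CC^d\setminus\{0\}$ with $\varphi(\lambda z)=\varphi(z)+\log|\lambda|$. Differences of such functions are functions on $\PP^{d-1}$, and $\MA(\varphi):=(dd^c\varphi)^{d-1}$ is a probability measure there. It depends weakly continuously on $\varphi$ under uniform convergence. The \emph{energy} $\calE$ is defined by $\calE(\max_j\log|z_j|)=0$ and
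$$
\calE(\varphi)-\calE(\varphi')=\frac1d\sum_{j=0}^{d-1}\int_{\PP^{d-1}}(\varphi-\varphi')\,(dd^c\varphi)^j\wedge(dd^c\varphi')^{d-1-j}.
$$
The \emph{Robin function} of $K$ is $\rho_K(z)=\limsup_{|\lambda|\to\infty}(V_K^*(\lambda z)-\log|\lambda|)$.

\begin{proposition}[\cite{Ru,BB}]\label{prop:energy}
\begin{enumerate}
\item If $\rho_K\in\calH$ then $\log\delta(K)=-\calE(\rho_K)$.
\item For $\varphi,\varphi'\in\calH$,
$$
\int(\varphi-\varphi')\MA(\varphi)\leq\calE(\varphi)-\calE(\varphi')\leq\int(\varphi-\varphi')\MA(\varphi').
$$
\item Let $\varphi\in\calH$ and $\kappa\in C(\PP^{d-1})$, and let $P_\eps$ be the largest function in $\calH$ below $\varphi+\eps\kappa$. Then $\calE(P_\eps)=\calE(\varphi)+\eps\int\kappa\MA(\varphi)+o(\eps)$.
\item If $K'\subset K$ are compact and $V_{K'},V_K$ are continuous, then
$$
\log\frac{\delta(K)}{\delta(K')}=\frac1d\sum_{j=0}^d\int_{\CC^d}(V_{K'}-V_K)\,(dd^cV_K)^j\wedge(dd^cV_{K'})^{d-j}.\eqno\qed
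$$
\end{enumerate}
\end{proposition}

The terms of the last sum are nonnegative, and integration by parts shows that they increase with $j$. Hence
\begin{equation}\label{eqn:twosided}
\frac1d\int V_{K'}\,d\mu_K\leq\log\frac{\delta(K)}{\delta(K')}\leq2\int V_{K'}\,d\mu_K.
\end{equation}
This applies to real convex bodies, whose extremal functions are continuous. For these we also need the formula of Burns, Levenberg, Ma`u and R\'ev\'esz.

\begin{proposition}[\cite{BLMR}]\label{prop:blmr}
Let $K\subset\RR^d$ be a convex body. For $x$ in its interior, let $U_x$ be the symmetric convex body consisting of all $v\in\RR^d$ for which some ellipse $t\mapsto x+a(\cos t-1)+v\sin t$, with $a\in\RR^d$, lies in $K$. Then $\mu_K(\partial K)=0$, and in the interior $\mu_K=\lambda_K(x)\,dx$ with $\lambda_K(x)=c_d\vol(U_x^\circ)$. Here $U_x^\circ$ is the polar body and $c_d>0$ depends only on $d$. \qed
\end{proposition}

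\section{Chebyshev constants of a sum}\label{sec:sums}

The next lemma is in the spirit of Bloom and Calvi's computation of the transfinite diameter of a Cartesian product \cite{BC}. We write $\binom\alpha\beta=\prod_j\binom{\alpha_j}{\beta_j}$.

\begin{lemma}\label{lem:cheb}
For compact $K,L\subset\CC^d$ and multi-indices $\beta,\gamma$,
$$
T_{\beta+\gamma}(K+L)\geq\binom{\beta+\gamma}{\beta}T_\beta(K)\,T_\gamma(L).
$$
\end{lemma}

\begin{proof}
The number $T_\beta(K)$ is the distance in $C(K)$ from $z^\beta$ to the span of the earlier monomials. By the Hahn-Banach theorem there is a complex measure $\ell$ on $K$, of total variation at most $1$, that annihilates the earlier monomials and satisfies $\int z^\beta d\ell=T_\beta(K)$. Choose $\ell'$ on $L$ in the same way for $\gamma$.

Let $p=z^{\beta+\gamma}+\hbox{earlier terms}$. Then $p(z+w)$ is a combination of monomials $z^{\beta'}w^{\gamma'}$ with $\beta'+\gamma'\preceq\beta+\gamma$. Such a monomial is annihilated by $\ell\otimes\ell'$ unless $\beta'\succeq\beta$ and $\gamma'\succeq\gamma$. In that case $\beta'=\beta$ and $\gamma'=\gamma$, because $\prec$ is compatible with addition. Therefore
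$$
\binom{\beta+\gamma}{\beta}T_\beta(K)T_\gamma(L)=\iint p(z+w)\,d\ell(z)\,d\ell'(w)\leq\|p\|_{K+L}.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:tau}
If $K$ and $L$ are non-pluripolar, then $\tau(K+L,\theta)\geq\tau(K,\theta)+\tau(L,\theta)$ for all $\theta\in\Sigma$.
\end{proposition}

\begin{proof}
Fix $s\in(0,1)$. Apply the lemma with $\beta_j=\lfloor sn\theta_j\rfloor$ and $\gamma_j=\lfloor(1-s)n\theta_j\rfloor$, take $n$-th roots, and let $n\to\infty$. By Stirling's formula,
$$
\tau(K+L,\theta)\geq\Bigl(\frac{\tau(K,\theta)}{s}\Bigr)^{s}\Bigl(\frac{\tau(L,\theta)}{1-s}\Bigr)^{1-s}.
$$
Now choose $s=\tau(K,\theta)/(\tau(K,\theta)+\tau(L,\theta))$.
\end{proof}

\begin{theorem}\label{thm:bm}
For all nonempty compact $K,L\subset\CC^d$ we have $\delta(K+L)\geq\delta(K)+\delta(L)$. If equality holds and $K,L$ are non-pluripolar, then
\begin{equation}\label{eqn:sametau}
\frac{\tau(K,\cdot)}{\delta(K)}=\frac{\tau(L,\cdot)}{\delta(L)}=\frac{\tau(K+L,\cdot)}{\delta(K+L)}\quad\hbox{on }\Sigma.
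\end{equation}
\end{theorem}

\begin{proof}
The set $K+L$ contains translates of $K$ and of $L$, so we may assume $\delta(K),\delta(L)>0$. Put $t=\delta(L)/(\delta(K)+\delta(L))$. By Proposition \ref{prop:tau},
$$
\frac{\tau(K+L,\theta)}{\delta(K)+\delta(L)}\geq(1-t)\frac{\tau(K,\theta)}{\delta(K)}+t\frac{\tau(L,\theta)}{\delta(L)}\geq\Bigl(\frac{\tau(K,\theta)}{\delta(K)}\Bigr)^{1-t}\Bigl(\frac{\tau(L,\theta)}{\delta(L)}\Bigr)^{t}.
$$
The logarithm of the last expression has integral zero over $\Sigma$, which proves the inequality. If equality holds, then both steps above are equalities almost everywhere, and hence everywhere by continuity.
\end{proof}

\section{Analytic discs}\label{sec:discs}

In this section $K\subset\CC^d$ is compact, convex and non-pluripolar. Let $\hat p$ denote the top degree homogeneous part of a polynomial $p$. For $r>1$ put
$$
K(r):=\{V_K\leq\log r\},\qquad K_\rho:=\{c\in\CC^d\colon|\hat p(c)|\leq\|p\|_K\hbox{ for all }p\}.
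$$

\begin{definition}\rm
Let $\calD(K)$ be the set of $f\in L^\infty(\TT,\CC^d)$ that take values in $K$ almost everywhere and have a Fourier series of the form
$$
f(\zeta)=c(f)\zeta+a(f)+\sum_{j\geq1}b_j\zeta^{-j}.
$$
We call these maps \emph{discs}, and extend them holomorphically to $|\zeta|>1$.
\end{definition}

The set $\calD(K)$ is convex, weak-$*$ compact, and invariant under rotations of $\zeta$. Uniformly in $f\in\calD(K)$,
\begin{equation}\label{eqn:expansion}
f(r)=c(f)r+a(f)+O(1/r)\quad\hbox{as }r\to\infty.
\end{equation}
If $K\subset\RR^d$, the discs are the ellipses $c\zeta+a+\bar c/\zeta$ in $K$, where $a\in\RR^d$.

The next proposition is a form of Lempert's disc formula \cite{Le,Mo}. We include a proof, which is the argument used by Alexander and Wermer \cite{AW} and S\l odkowski \cite{Sl} for hulls with convex fibres.

\begin{proposition}\label{prop:discs}
We have $K(r)=\{f(r)\colon f\in\calD(K)\}$ and $K_\rho=\{c(f)\colon f\in\calD(K)\}$.
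\end{proposition}

\begin{proof}
Let $X=\{(\lambda z,\lambda)\colon z\in K,\ \lambda\in\TT\}$. This set is circled, so its polynomial hull $\hat X$ is determined by homogeneous polynomials. Thus $z\in K(r)$ if and only if $(z/r,1/r)\in\hat X$, and $c\in K_\rho$ if and only if $(c,0)\in\hat X$.

If $f\in\calD(K)$, then $\lambda\mapsto(\lambda f(1/\lambda),\lambda)$ is bounded and holomorphic on the unit disc, with boundary values in $X$. Its image therefore lies in $\hat X$.

Conversely, let $(y,\lambda_0)\in\hat X$ with $|\lambda_0|<1$. Take a representing probability measure for this point, and regard it as a measure on $K\times\TT$. Its marginal on $\TT$ is the harmonic measure $\omega$ of $\lambda_0$. Let $F(\lambda)$ be the conditional expectation of $z$ given $\lambda$. Then $F(\lambda)\in K$ by convexity, and
$$
\int\lambda F(\lambda)q(\lambda)\,d\omega=y\,q(\lambda_0)
$$
for every polynomial $q$. The choices $q=(\lambda-\lambda_0)(1-\bar\lambda_0\lambda)\lambda^j$, $j\geq0$, show that $\lambda F\in H^\infty$. The choice $q=1$ shows that its value at $\lambda_0$ is $y$. So $f(\zeta)=F(1/\zeta)$ is the required disc.
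\end{proof}

In particular, $K(r)$ and $K_\rho$ are compact and convex. The set $K_\rho$ is circled, and it is a neighborhood of $0$ because $V_K\leq\log^+|z|+C$. So it is the unit ball of a norm $\|\cdot\|_{K_\rho}$. By (\ref{eqn:expansion}), the convex sets $K(r)$ and $rK_\rho$ stay at bounded Hausdorff distance. Therefore
\begin{equation}\label{eqn:robin}
\rho_K=\log\|\cdot\|_{K_\rho},
\end{equation}
that is, $K_\rho$ is the \emph{Robin indicatrix} of $K$.

We record three properties of $K(r)$. First, $K(r)$ decreases to $K$ as $r\searrow1$, since $K$ is polynomially convex. Second, $K(r)$ has nonempty interior in $\CC^d$, since the upper semicontinuous function $V_K^*$ vanishes somewhere on $K$. Third,
\begin{equation}\label{eqn:scaling}
K(r)_\rho=rK_\rho.
\end{equation}
Here one inclusion follows from $\|p\|_{K(r)}\leq r^{\deg p}\|p\|_K$, and the other from the discs $f(r\zeta)$.

\begin{lemma}\label{lem:vertex}
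Let $e=(1,0,\ldots,0)$. Then $\tau(K,\theta)\to R:=1/\|e\|_{K_\rho}$ as $\theta\to e$ in $\Sigma$.
\end{lemma}

\begin{proof}
If $r>R$, there is a polynomial $p$ of some degree $k\geq1$ with $\hat p(e)=1$ and $\|p\|_K<r^k$. Its leading term is $z_1^k$. Multiplying powers of $p$ by monomials gives $\tau(K,\theta)\leq r^{\theta_1}C^{1-\theta_1}$, where $C=\max_K|z|$.

If $0<r<R$, then $K_\rho$ contains a polydisc with radii $(r,\eta,\ldots,\eta)$ for some $\eta>0$. For $p=z^\alpha+\hbox{earlier terms}$, Cauchy's estimate gives
$$
\|p\|_K\geq\|\hat p\|_{K_\rho}\geq r^{\alpha_1}\eta^{|\alpha|-\alpha_1},
$$
where the middle term is a sup norm. Hence $\tau(K,\theta)\geq r^{\theta_1}\eta^{1-\theta_1}$.
\end{proof}

Write $H_K(r,\xi):=h_{K(r)}(\xi)$. We say that $f\in\calD(K)$ is \emph{optimal at $(r,\xi)$} if $\re(\xi\cdot f(r))=H_K(r,\xi)$.

\begin{lemma}\label{lem:mix}
Let $f,g\in\calD(K)$ with $c(f)=c(g)=c$.
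\begin{enumerate}
\item If $f$ is optimal at $(r,\xi)$, then so is $g$.
\item If $c$ is an extreme point of $K_\rho$, then $a(f)=a(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\chi_\pm=\frac12\pm\frac14(\zeta+1/\zeta)$ take values in $[0,1]$ on $\TT$, and $g-f$ is bounded at infinity. So $f+\chi_\pm(g-f)\in\calD(K)$.

If $f$ is optimal, then $\chi_\pm(r)\re(\xi\cdot(g-f)(r))\leq0$. Since $\chi_-(r)<0<\chi_+(r)$, part 1 follows. The leading coefficients of the two new discs are $c\pm\frac14(a(g)-a(f))$, which gives part 2.
\end{proof}

For an extreme point $c$ of $K_\rho$, we denote the common constant term by $a_K(c)$. Rotating $\zeta$ shows that $a_K(\omega c)=a_K(c)$ for $\omega\in\TT$.

\section{The case of equality}\label{sec:equality}

\begin{proposition}\label{prop:rigid}
Let $K,L\subset\CC^d$ be compact, convex and non-pluripolar. Let $0<t<1$ and $M=(1-t)K+tL$. If $K_\rho=L_\rho=M_\rho$, then $K$ is a translate of $L$.
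\end{proposition}

\begin{proof}
Write $A$ for the common indicatrix.

\emph{Step 1: reduction to sets with interior.} By Proposition \ref{prop:discs}, the set $M'=(1-t)K(r)+tL(r)$ is contained in $M(r)$. So $M'_\rho\subset rA$ by (\ref{eqn:scaling}). Convex combinations of discs give the reverse inclusion. Thus the pair $K(r),L(r)$ satisfies the hypothesis. If these two sets are translates for every $r>1$, then so are $K$ and $L$. We may therefore assume, after translating, that $0$ is an interior point of $K$ and $L$, and hence of $M$.

\emph{Step 2: optimal discs with the same leading coefficient.} Fix $r>1$ and $\xi\in\CC^d$. Let $c\in A$ be the leading coefficient of a disc in $\calD(M)$ that is optimal at $(r,\xi)$. Choose $f\in\calD(K)$ and $g\in\calD(L)$ with $c(f)=c(g)=c$. By Lemma \ref{lem:mix}, $(1-t)f+tg$ is optimal for $M$ at $(r,\xi)$. Then $f$ is optimal for $K$ and $g$ is optimal for $L$, since improving either would improve their combination.

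\emph{Step 3: moving the poles.} We claim that these discs satisfy
\begin{equation}\label{eqn:speeds}
\re(\xi\cdot f'(r))=\re(\xi\cdot g'(r)).
\end{equation}
For small real $s$, let $\Phi_s(\zeta)=(\zeta+s)/(1+s\zeta)$. This map preserves $\TT$ and is an automorphism of $\{|\zeta|>1\}\cup\{\infty\}$. Write $f=c\zeta+f_0$ and $g=c\zeta+g_0$, and set
$$
G_s:=c\zeta+(1-t)\,f_0\circ\Phi_{ts}+t\,g_0\circ\Phi_{-(1-t)s}.
$$
Then $G_s-c\zeta$ is bounded and holomorphic for $|\zeta|>1$.

Uniformly on $\TT$ we have $\Phi_s(\zeta)=\zeta+s(1-\zeta^2)+O(s^2)$, and so $(1-t)\Phi_{ts}+t\Phi_{-(1-t)s}=\zeta+O(s^2)$. Hence on $\TT$ the map $G_s$ is within $O(s^2)$ of
$$
(1-t)\,f\circ\Phi_{ts}+t\,g\circ\Phi_{-(1-t)s},
$$
which takes values in $M$. Since $0$ is interior to $M$, it follows that $G_s/(1+Cs^2)\in\calD(M)$ for some $C$. Therefore
$$
\re(\xi\cdot G_s(r))\leq(1+Cs^2)H_M(r,\xi),
$$
with equality at $s=0$. So the derivative of the left side vanishes at $s=0$. That derivative is $t(1-t)(1-r^2)\re(\xi\cdot(f'(r)-g'(r)))$, which proves (\ref{eqn:speeds}).

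The function $H_K(\cdot,\xi)$ is locally Lipschitz on $(1,\infty)$. It dominates $\re(\xi\cdot f(\cdot))$ and agrees with it at $r$. So its derivative at $r$, if it exists, is $\re(\xi\cdot f'(r))$. The same holds for $L$ and $g$. By (\ref{eqn:speeds}), $H_K(r,\xi)-H_L(r,\xi)$ does not depend on $r$. Letting $r\searrow1$, we get
\begin{equation}\label{eqn:D}
H_K(r,\cdot)-H_L(r,\cdot)=h_K-h_L=:D\quad\hbox{for all }r>1.
\end{equation}

\emph{Step 4: $D$ is linear.} Write $\nabla D(\xi)=v$ if the differential of $D$ at $\xi$ is $\eta\mapsto\re(\eta\cdot v)$. At almost every $\xi$, the convex functions $h_A$, $H_K(j,\cdot)$ and $H_L(j,\cdot)$, $j=2,3,\ldots$, are all differentiable. Fix such a $\xi$. Then $\re(\xi\cdot c)$ is maximized over $A$ at a single point $c_\xi$, which is an extreme point.

Let $f_j,g_j$ be the discs given by Step 2 at $(j,\xi)$. The gradient of a support function is the point where the maximum is attained. So by (\ref{eqn:D}) and (\ref{eqn:expansion}),
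$$
\nabla D(\xi)=f_j(j)-g_j(j)=a(f_j)-a(g_j)+O(1/j).
$$
By (\ref{eqn:expansion}) and optimality, $c(f_j)=c(g_j)\to c_\xi$. Passing to weak-$*$ limits along a subsequence gives
$$
\nabla D(\xi)=a_K(c_\xi)-a_L(c_\xi).
$$
Since $A$ is circled, $c_{i\xi}=-ic_\xi$. Hence $\nabla D(i\xi)=\nabla D(\xi)$ for almost every $\xi$.

The Lipschitz function $\Psi(\xi)=D(\xi)-iD(i\xi)$ therefore has, almost everywhere, the complex linear differential $\eta\mapsto\eta\cdot\nabla D(\xi)$. So $\Psi$ is entire. It has bounded derivatives and vanishes at $0$, so $\Psi(\xi)=\xi\cdot v$ for a fixed $v$. Thus $h_K(\xi)=h_L(\xi)+\re(\xi\cdot v)$, and $K=L+v$.
\end{proof}

\begin{theorem}\label{thm:equality}
Let $K,L\subset\CC^d$ be compact, convex and non-pluripolar. Then $\delta(K+L)=\delta(K)+\delta(L)$ if and only if $L=\lambda K+v$ for some $\lambda>0$ and $v\in\CC^d$.
\end{theorem}

\begin{proof}
Homothetic convex sets give equality. Conversely, suppose equality holds, and put
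$$
K'=K/\delta(K),\qquad L'=L/\delta(L),\qquad M=(K+L)/\delta(K+L).
$$
Then $M=(1-t)K'+tL'$ for some $t\in(0,1)$. By (\ref{eqn:sametau}) and Lemma \ref{lem:vertex}, the norms defined by $K'_\rho$, $L'_\rho$ and $M_\rho$ agree at $(1,0,\ldots,0)$. Unitary maps preserve $\delta$, and commute with sums and with $K\mapsto K_\rho$. So the three norms agree at every unit vector, and Proposition \ref{prop:rigid} applies.
\end{proof}

\section{The polar of the Robin indicatrix}\label{sec:polar}

From now on $d\geq2$. If $A$ is the unit ball of a norm on $\CC^d$, then $h_A$ is the dual norm, and both $\log\|\cdot\|_A$ and $\log h_A$ belong to $\calH$. The next lemma is an instance of the invariance of Monge-Amp\`ere measures under Legendre transformations; compare \cite{Le} and \cite{BCKR}.

\begin{lemma}\label{lem:dual}
The sum $\calE(\log\|\cdot\|_A)+\calE(\log h_A)$ does not depend on $A$.
\end{lemma}

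\begin{proof}
The energy is continuous under uniform convergence, so we may assume that $\partial A$ is smooth and positively curved. Let $B$ be the Euclidean ball, and put $A_s=(1-s)A+sB$, $\varphi_s=\log\|\cdot\|_{A_s}$ and $\varphi_s^*=\log h_{A_s}$.

For $c\in\partial A_s$ let $w=2\,\partial\varphi_s/\partial c$. Then $w\cdot c=1$, $h_{A_s}(w)=1$ and $c=2\,\partial\varphi_s^*/\partial w$, and $[c]\mapsto[w]$ is a diffeomorphism of $\PP^{d-1}$. On the manifold of such pairs $(c,w)$ we have $w\cdot dc+c\cdot dw=0$, that is, $\partial\varphi_s=-\partial\varphi_s^*$. Applying $d$, we see that the diffeomorphism pulls $dd^c\varphi_s^*$ back to $-dd^c\varphi_s$. It therefore carries the measure $\MA(\varphi_s)$ to $\MA(\varphi_s^*)$.

For such a pair, the function $s'\mapsto\varphi_{s'}(c)+\varphi^*_{s'}(w)$ is nonnegative and vanishes at $s$. Hence $\dot\varphi_s(c)=-\dot\varphi_s^*(w)$ for $0<s<1$. By Proposition \ref{prop:energy}(2),
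$$
\frac{d}{ds}\bigl(\calE(\varphi_s)+\calE(\varphi^*_s)\bigr)=\int\dot\varphi_s\MA(\varphi_s)+\int\dot\varphi_s^*\MA(\varphi_s^*)=0.\qedhere
$$
\end{proof}

Combining the lemma with (\ref{eqn:robin}) and Proposition \ref{prop:energy}(1), we obtain a constant $C_d$ such that
\begin{equation}\label{eqn:dualformula}
\log\delta(K)=\calE(\log h_{K_\rho})+C_d
\end{equation}
for all non-pluripolar compact convex $K$.

\begin{lemma}\label{lem:null}
Let $N$ be a norm on $\CC^d$. Let $Z\subset\PP^{d-1}$ be the set of points $[w]$ for which there is $y\neq0$ with $N(w+\lambda y)=N(w)$ for all $|\lambda|\leq1$. Then $Z$ is a Borel set of $\MA(\log N)$-measure zero.
\end{lemma}

\begin{proof}
Put $\varphi=\log N$ and $\mu=\MA(\varphi)$, and normalize $N(w)=1$. The set $Z$ is the union of the compact sets $Z_j$ on which one can take $|y|\geq1/j$. The vector $y$ is never parallel to $w$. So by compactness there is $\eta_j>0$ such that, for all these pairs $(w,y)$, the mean of $\log|w+\lambda y|$ over $\lambda\in\TT$ is at least $\log|w|+\eta_j$.

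Apply Proposition \ref{prop:energy}(3) with $\kappa=\varphi-\log|\cdot|$ and $\eps>0$. The sub-mean inequality for $P_\eps$ on the disc $w+\lambda y$ gives $P_\eps\leq\varphi+\eps\kappa-\eps\eta_j$ on $Z_j$. By Proposition \ref{prop:energy}(2),
$$
\eps\int\kappa\,d\mu+o(\eps)=\calE(P_\eps)-\calE(\varphi)\leq\int(P_\eps-\varphi)\,d\mu\leq\eps\int\kappa\,d\mu-\eps\eta_j\mu(Z_j).
$$
Hence $\mu(Z_j)=0$.
\end{proof}

\section{The equilibrium measure near the boundary}\label{sec:boundary}

In this section and the next, $K\subset\RR^d$ is a convex body with $0$ in its interior. The letters $C$ and $c_0$ denote positive constants depending only on $K$, and $dy$ denotes $(d-1)$-dimensional measure on $\partial K$. In the coordinates $x=ry$, with $y\in\partial K$ and $\frac12\leq r\leq1$, Lebesgue measure is comparable to $dr\,dy$.

\begin{proposition}\label{prop:layer}
There is $\omega\in L^1(\partial K)$ such that
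$$
\lambda_K(ry)\leq\frac{\omega(y)}{\sqrt{1-r}}\quad\hbox{for }y\in\partial K\hbox{ and }\tfrac12\leq r<1.
$$
\end{proposition}

\begin{proof}
Put $\omega_r(y)=\sqrt{1-r}\,\lambda_K(ry)$. We first show that
\begin{equation}\label{eqn:monotone}
\omega_r(y)\leq C\omega_{r'}(y)\quad\hbox{for }\tfrac12\leq r\leq r'<1.
\end{equation}
Let $u$ be an outer unit normal at $y$. Along an ellipse in $K$ starting at $ry$, the function $h_K(u)-u\cdot x$ is nonnegative, has bounded second derivative, and has initial value $(1-r)h_K(u)$. Hence $|u\cdot v|\leq C\sqrt{1-r}$ for all $v\in U_{ry}$. On the other hand, the degenerate ellipse $[0,y]$ shows that $\sqrt{r(1-r)}\,y\in U_{ry}$, and $u\cdot y\geq c_0$.

Since $U_{ry}$ is convex and symmetric, its volume is therefore comparable to $\sqrt{1-r}\,s_r$, where $s_r=\vol_{d-1}(U_{ry}\cap u^\perp)$. By John's theorem, $\vol(U_{ry})\vol(U_{ry}^\circ)$ is comparable to $1$. So $\omega_r(y)$ is comparable to $1/s_r$ by Proposition \ref{prop:blmr}. Scaling ellipses about the origin gives $\frac{r}{r'}U_{r'y}\subset U_{ry}$. Thus $s_{r'}\leq2^{d-1}s_r$, which proves (\ref{eqn:monotone}).

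Next let $\eps>0$ be small and $K'=(1-2\eps)K$. If $x=ry$ with $1-\eps\leq r\leq1$, then $u\cdot x$ lies at distance at least $c_0\eps$ from the interval $u\cdot K'$. Comparison with the extremal function of that interval gives $V_{K'}(x)\geq c_0\sqrt\eps$. By (\ref{eqn:twosided}),
$$
c_0\sqrt\eps\;\mu_K\bigl(K\setminus(1-\eps)K\bigr)\leq-d\log(1-2\eps).
$$
By (\ref{eqn:monotone}), the measure on the left is at least $c_0\sqrt\eps\int\omega_{1-\eps}\,dy$. Hence $\int\omega_{1-\eps}\,dy\leq C$. Now take $\omega=C\liminf_{j\to\infty}\omega_{1-1/j}$, and apply (\ref{eqn:monotone}) and Fatou's lemma.
\end{proof}

For $F\subset\Sph$, let $\Gamma(F)$ be the set of points of $\partial K$ that have an outer normal in $F$. The \emph{surface area measure} of $K$ is $S_K(F)=\int_{\Gamma(F)}dy$.

\begin{corollary}\label{cor:cut}
Let $\psi\in C(\Sph)$ satisfy $0\leq\psi\leq1$ and have support $F$. Then
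$$
\limsup_{\eps\searrow0}\frac1\eps\log\frac{\delta(K)}{\delta(W(h_K-\eps\psi))}\leq C\int_{\Gamma(F)}\omega\,dy.
$$
\end{corollary}

\begin{proof}
The body $K_\eps=W(h_K-\eps\psi)$ contains $(1-C\eps)K$. Restricting polynomials to lines through $0$ shows that $V_{K_\eps}\leq C\sqrt\eps$ on $K$.

Let $O$ be a neighborhood in $\partial K$ of the compact set $\Gamma(F)$. If $x\in K\setminus K_\eps$, then $u\cdot x>h_K(u)-\eps$ for some $u\in F$. So by compactness, for small $\eps$,
$$
K\setminus K_\eps\subset\{ry\colon y\in O,\ 1-C\eps\leq r\leq1\}.
$$
By Propositions \ref{prop:blmr} and \ref{prop:layer}, this set has $\mu_K$-measure at most $C\sqrt\eps\int_O\omega\,dy$. Apply (\ref{eqn:twosided}), and then shrink $O$ to $\Gamma(F)$.
\end{proof}

\section{Contact measures and the first variation}\label{sec:contact}

For $w\in\CC^d$, let $\calM(w)$ be the set of finite positive measures $m$ on $\TT\times\Sph$ such that
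$$
\int u\,dm(\zeta,u)=0,\qquad\int2\zeta u\,dm(\zeta,u)=w.
$$
For $m\in\calM(w)$ and any ellipse $f=c\zeta+a+\bar c/\zeta$ with $a\in\RR^d$,
\begin{equation}\label{eqn:pairing}
\int u\cdot f(\zeta)\,dm=\re(w\cdot c).
\end{equation}

Let $h\in C(\Sph)$ be positive, and let $N_h$ be the support function of $W(h)_\rho$. By Proposition \ref{prop:discs}, $N_h(w)$ is the maximum of $\re(w\cdot c)$ subject to $u\cdot f(\zeta)\leq h(u)$ for all $(\zeta,u)$. This is a linear program in $(a,c)$ whose constraints hold strictly at $f=0$. So duality gives
\begin{equation}\label{eqn:lp}
N_h(w)=\min\Bigl\{\int h(u)\,dm\colon m\in\calM(w)\Bigr\}.
\end{equation}

Now fix $h=h_K$, and put $N=N_h$ and $\mu=\MA(\log N)$. We represent points of $\PP^{d-1}$ by vectors with $N(w)=1$.

\begin{definition}\rm
A \emph{contact measure} for $w$ is a minimizer in (\ref{eqn:lp}). The set of these is denoted by $\Opt(w)$.
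\end{definition}

Contact measures have mass at most $1/\min h$. Multiplying $w$ by a unimodular constant rotates them in $\zeta$ and leaves their marginals on $\Sph$ unchanged.

\begin{remark}\label{rem:contact}\rm
Let $f$ be an ellipse in $K$ with $\re(w\cdot c(f))=1$. By (\ref{eqn:pairing}), every $m\in\Opt(w)$ is supported on the pairs $(\zeta,u)$ with $u\cdot f(\zeta)=h(u)$, that is, on the contacts of the ellipse with supporting hyperplanes. The condition $\int u\,dm=0$ is a positive linear dependence among their normals. For a polytope, the minimal dependences among facet normals give the supporting simplices and strips of \cite{Ma}.
\end{remark}

\begin{lemma}\label{lem:onesided}
For $\psi\in C(\Sph)$, the function $q_\psi(w):=\min_{m\in\Opt(w)}\int\psi(u)\,dm$ is a bounded Borel function on $\PP^{d-1}$, and
$$
\lim_{\eps\searrow0}\frac1\eps\log\frac{\delta(W(h+\eps\psi))}{\delta(K)}=\int q_\psi\,d\mu.
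$$
\end{lemma}

\begin{proof}
Put $\varphi_\eps=\log N_{h+\eps\psi}$ and $q^\eps=(\varphi_\eps-\varphi_0)/\eps$ for small $\eps>0$. The functions $q^\eps$ are continuous and uniformly bounded. By (\ref{eqn:lp}), $\varphi_\eps(w)$ is concave in $\eps$, so $q^\eps$ increases as $\eps\searrow0$.

The limit is $q_\psi$. Indeed, testing (\ref{eqn:lp}) with elements of $\Opt(w)$ bounds it above by $q_\psi$. For the lower bound, let $m_\eps$ be a minimizer for $h+\eps\psi$. Then $N_{h+\eps\psi}(w)\geq1+\eps\int\psi\,dm_\eps$, and the weak limit points of $m_\eps$ lie in $\Opt(w)$.

By (\ref{eqn:dualformula}) and Proposition \ref{prop:energy}(2), for $0<\eps<\eps_0$,
$$
\int q^{\eps_0}\MA(\varphi_\eps)\leq\int q^\eps\MA(\varphi_\eps)\leq\frac1\eps\log\frac{\delta(W(h+\eps\psi))}{\delta(K)}\leq\int q_\psi\,d\mu.
$$
Let $\eps\to0$, using $\MA(\varphi_\eps)\to\mu$, and then let $\eps_0\to0$.
\end{proof}

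To obtain a derivative that is linear in $\psi$, we must show that contact measures are unique for $\mu$-almost every $w$. For a measure $m$ on $\TT\times\Sph$, let $k_m$ be the marginal on $\TT$ of the $\RR^d$-valued measure $u\,dm$. Let $Z$ be the $\mu$-null set of Lemma \ref{lem:null}.

\begin{lemma}\label{lem:k}
If $[w]\notin Z$, then $k_m$ is the same for all $m\in\Opt(w)$.
\end{lemma}

\begin{proof}
Suppose $m_1,m_2\in\Opt(w)$ and $k=k_{m_2}-k_{m_1}\neq0$. The measure $k$ is real, and its moments $\int\zeta^n\,dk$ vanish for $n=0,\pm1$. Let $j\geq2$ be the least index with $y:=\frac12\int\zeta^j\,dk\neq0$. For $|\lambda|\leq1$ put
$$
\chi=\tfrac12+\tfrac12\re(\lambda\zeta^{j-1}),\qquad m=(1-\chi)m_1+\chi m_2.
$$
Then $m$ is positive. All moments of $k$ of order $|n|<j$ vanish, so $\int\chi\,dk=0$ and $\int2\zeta\chi\,dk=\lambda y$. Thus $m\in\calM(w+\lambda y)$.

Let $f$ be as in Remark \ref{rem:contact}, and put $c=c(f)$. Since $K_\rho$ is circled, $|w\cdot c|\leq1$, so $w\cdot c=1$. On the support of $m$ we have $h(u)=u\cdot f(\zeta)$. By (\ref{eqn:lp}) and (\ref{eqn:pairing}),
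$$
|1+\lambda y\cdot c|\leq N(w+\lambda y)\leq\int h\,dm=1+\re(\lambda y\cdot c).
$$
This holds for all $|\lambda|\leq1$, which forces $y\cdot c=0$ and $N(w+\lambda y)=1$. So $[w]\in Z$.
\end{proof}

Let $[w]\notin Z$, and write $k_w$ for the common value of $k_m$. Take its polar decomposition $k_w=u_w(\zeta)|k_w|$, and let $m_w$ be the image of $|k_w|$ under $\zeta\mapsto(\zeta,u_w(\zeta))$. Then $m_w\in\calM(w)$.

Any $m\in\Opt(w)$ disintegrates as $m=\int m^\zeta\,d\pi(\zeta)$, with probability measures $m^\zeta$ on $\Sph$. If $b(\zeta)=\int u\,dm^\zeta$, then $k_w=b\,\pi$. For every compact convex $L\subset\RR^d$, Jensen's inequality gives
\begin{equation}\label{eqn:jensen}
\int h_L\,dm\geq\int h_L(b(\zeta))\,d\pi=\int h_L\,dm_w.
\end{equation}
Taking $L=K$ shows that $m_w\in\Opt(w)$. It follows that $\int h_L\,dm_w=q_{h_L}(w)$ for every $L$.

Let $\sigma_w$ be the marginal of $m_w$ on $\Sph$. Differences of support functions are dense in $C(\Sph)$, so $\sigma_w$ depends measurably on $[w]$. We may therefore define
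$$
\sigma_K:=\int_{\PP^{d-1}}\sigma_w\,d\mu([w]).
$$

\begin{theorem}\label{thm:variation}
The measure $\sigma_K$ is absolutely continuous with respect to $S_K$. For all $\psi\in C(\Sph)$,
\begin{equation}\label{eqn:variation}
\frac{d}{d\eps}\Big|_{\eps=0}\log\delta\bigl(W(h_K+\eps\psi)\bigr)=\int\psi\,d\sigma_K.
\end{equation}
\end{theorem}

\begin{proof}
Let $F\subset\Sph$ be compact with $S_K(F)=0$. Take $\psi\in C(\Sph)$ with $0\leq\psi\leq1$ and $\psi=1$ on $F$, and let $F'$ be its support. Since $q_{-\psi}(w)\leq-\int\psi\,d\sigma_w$, Lemma \ref{lem:onesided} and Corollary \ref{cor:cut} give
$$
\sigma_K(F)\leq\int\psi\,d\sigma_K\leq-\int q_{-\psi}\,d\mu\leq C\int_{\Gamma(F')}\omega\,dy.
$$
As $F'$ decreases to $F$, the set $\Gamma(F')$ decreases to the null set $\Gamma(F)$. Hence $\sigma_K(F)=0$, which proves absolute continuity.

Almost every point of $\partial K$ has a unique outer normal. So $S_K$, and hence $\sigma_K$, is concentrated on a Borel set $R$ of vectors each of which is the unique normal at some boundary point. Consequently, for $\mu$-almost every $[w]\notin Z$, we have $u_w(\zeta)\in R$ for $|k_w|$-almost every $\zeta$.

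Fix such a $w$, and let $m\in\Opt(w)$. Equality holds in (\ref{eqn:jensen}) for $L=K$, so $\int h\,dm^\zeta=h(b(\zeta))$ for $\pi$-almost every $\zeta$. Since $h>0$, this implies $b(\zeta)\neq0$. Thus $\pi$ and $|k_w|$ have the same null sets, and $b/|b|=u_w$ almost everywhere. If $u_w(\zeta)$ is the unique normal at $y\in\partial K$, then
$$
\int\bigl(h(u)-u\cdot y\bigr)\,dm^\zeta(u)=h(b(\zeta))-b(\zeta)\cdot y=0.
$$
The integrand is positive except at $u_w(\zeta)$. So $m^\zeta$ is the point mass there, and $m=m_w$.

We conclude that $q_\psi(w)=\int\psi\,d\sigma_w$ almost everywhere, for every $\psi\in C(\Sph)$. Lemma \ref{lem:onesided}, applied to $\psi$ and $-\psi$, now gives (\ref{eqn:variation}).
\end{proof}

Formula (\ref{eqn:variation}) determines $\sigma_K$ and is invariant under translations. So it defines $\sigma_K$ for every convex body, wherever the origin lies. We have $\sigma_{\lambda K}=\sigma_K/\lambda$ for $\lambda>0$, and the choice $\psi=h_K$ gives $\int h_K\,d\sigma_K=1$.

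\section{The Minkowski problem}\label{sec:minkowski}

\begin{corollary}\label{cor:first}
For convex bodies $K,L\subset\RR^d$,
$$
\int h_L\,d\sigma_K\geq\frac{\delta(L)}{\delta(K)},
$$
with equality if and only if $K$ and $L$ are homothetic.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:bm}, the function $\eps\mapsto\delta(K+\eps L)$ is concave on $[0,\infty)$ and is at least $\delta(K)+\eps\delta(L)$. By Theorem \ref{thm:variation}, its derivative at $0$ is $\delta(K)\int h_L\,d\sigma_K$. This proves the inequality, and homothetic bodies clearly give equality. Conversely, equality and concavity imply $\delta(K+L)\leq\delta(K)+\delta(L)$, so Theorem \ref{thm:equality} applies.
\end{proof}

With these results in hand, the classical variational method applies, as it does for volume \cite{Sc} and for Newtonian capacity \cite{Je2}.

\begin{theorem}\label{thm:minkowski}
Let $\nu$ be a finite positive measure on $\Sph$. There is a convex body $K\subset\RR^d$ with $\sigma_K=\nu$ if and only if $\int u\,d\nu=0$ and $\nu$ is not concentrated on a great subsphere. The body is unique up to translation.
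\end{theorem}

\begin{proof}
\emph{Necessity.} Taking $\psi$ linear in (\ref{eqn:variation}) gives $\int u\,d\sigma_K=0$. Let $e\in\Sph$. The image of $K$ under $x\mapsto x+\eps(e\cdot x)e$ has transfinite diameter $(1+\eps)^{1/d}\delta(K)$, and is contained in $K+C\eps[-e,e]$. Hence $C\int|u\cdot e|\,d\sigma_K\geq1/d$, so $\sigma_K$ is not concentrated on $e^\perp$.

\emph{Existence.} Minimize $\int h_K\,d\nu$ over compact convex sets $K\subset\RR^d$ with $\delta(K)\geq1$. The problem is translation invariant, so we may assume $0\in K$. By the hypotheses on $\nu$, there is $c_\nu>0$ such that
$$
\int h_K\,d\nu\geq\int\max\{u\cdot x,0\}\,d\nu\geq c_\nu|x|\quad\hbox{for all }x\in K.
$$
So a minimizing sequence is bounded, and has a subsequence that converges in the Hausdorff metric to some $K$. Every closed neighborhood of $K$ has transfinite diameter at least $1$, so $\delta(K)\geq1$ by Proposition \ref{prop:za}. Thus $K$ is a minimizer. It is non-pluripolar, so it lies in no hyperplane and is a convex body.

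By homogeneity, $K$ minimizes $\int h_L\,d\nu/\delta(L)$ over all convex bodies $L$. The support function of $W(h_K+\eps\psi)$ is at most $h_K+\eps\psi$. Therefore
$$
\eps\longmapsto\log\int(h_K+\eps\psi)\,d\nu-\log\delta\bigl(W(h_K+\eps\psi)\bigr)
$$
has a local minimum at $\eps=0$, for every $\psi\in C(\Sph)$. By Theorem \ref{thm:variation}, $\sigma_K=\nu/\int h_K\,d\nu$. A dilate of $K$ solves the problem.

\emph{Uniqueness.} If $\sigma_K=\sigma_L$, then Corollary \ref{cor:first} gives
$$
1=\int h_L\,d\sigma_L=\int h_L\,d\sigma_K\geq\frac{\delta(L)}{\delta(K)}.
$$
By symmetry $\delta(K)=\delta(L)$, so equality holds. The bodies are then homothetic with the same transfinite diameter, and hence are translates.
\end{proof}

We end with the case of polytopes.

\begin{corollary}
Let $u_1,\ldots,u_n$ be distinct unit vectors that span $\RR^d$, and let $\nu_1,\ldots,\nu_n>0$ satisfy $\sum\nu_ju_j=0$. Up to translation, there is exactly one polytope $K=\{x\colon u_j\cdot x\leq h_j\hbox{ for all }j\}$ that has a facet with each normal $u_j$ and satisfies
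$$
\frac{\partial\log\delta(K)}{\partial h_j}=\nu_j\qquad(j=1,\ldots,n).
$$
\end{corollary}

\begin{proof}
Let $P$ be any polytope with facet normals $u_1,\ldots,u_n$. By absolute continuity, $\sigma_P$ is concentrated on these vectors. If $\psi$ is continuous and $\psi(u_j)=\psi_j$, then $W(h_P+\eps\psi)$ is contained in the polytope with support numbers $h_j+\eps\psi_j$. Choosing $\psi$ large away from the $u_j$ does not affect $\int\psi\,d\sigma_P$. Hence, by (\ref{eqn:variation}), the concave function $(h_1,\ldots,h_n)\mapsto\log\delta$ has one-sided derivative at least $\sum\psi_j\sigma_P(\{u_j\})$ in every direction $(\psi_j)$. It is therefore differentiable at $P$, with $\partial\log\delta/\partial h_j=\sigma_P(\{u_j\})$. Uniqueness now follows from Theorem \ref{thm:minkowski}.

For existence, let $K$ solve $\sigma_K=\sum\nu_j\delta_{u_j}$, where $\delta_{u_j}$ is the point mass at $u_j$. Let $P\supset K$ be the polytope with support numbers $h_K(u_j)$. Then
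$$
1=\int h_P\,d\sigma_K\geq\frac{\delta(P)}{\delta(K)}\geq1,
$$
so $P=K$ by Corollary \ref{cor:first}. Finally, $S_K(\{u_j\})>0$ by absolute continuity, so each $u_j$ is a facet normal.
\end{proof}

\end{document}
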